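\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\A}{{\mathscr A}}
\newcommand{\F}{{\mathscr F}}
\newcommand{\G}{{\mathscr G}}
\newcommand{\K}{{\mathscr K}}
\newcommand{\U}{{\mathscr U}}
\newcommand{\V}{{\mathscr V}}
\newcommand{\sH}{{\mathscr H}}
\newcommand{\sI}{{\mathscr I}}
\newcommand{\sP}{{\mathscr P}}
\newcommand{\sQ}{{\mathscr Q}}
\newcommand{\ko}{{\mathscr O}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\SheafHom}{{\mathscr H}om}
\newcommand{\id}{{\rm id}}
\newcommand{\tr}{{\rm tr}}

\begin{document}
\title[Integral transforms and the Cayley--Hamilton theorem]
{Integral Transforms of $K3$ Surfaces and the Cayley--Hamilton Theorem}
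\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a smooth projective moduli space of stable sheaves on a $K3$ surface $X$, of dimension $2n\geq 4$, and let $\A$ be the kernel of the monad on $D^b(X)$ defined by a twisted universal sheaf. Markman and Mehrotra proved that
\begin{enumerate}
\item a natural morphism $\alpha:\bigoplus_{k=0}^{n-1}\ko_{\Delta_X}[-2k]\to\A$ is an isomorphism when $M$ is the Hilbert scheme of points, and
\item $\ko_{\Delta_X}$ is a direct summand of $\A$ for every $M$.
\end{enumerate}
We obtain both statements from one short argument, which applies the Cayley--Hamilton theorem to an Atiyah class over $M\times M$. The argument does not use the geometry of Hilbert schemes. It shows that $\alpha$ is an isomorphism for every $M$, which proves a conjecture of Addington.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

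\subsection{A split monad}
Let $X$ be a complex projective $K3$ surface, $v$ a primitive Mukai vector with $(v,v)=2n-2$, $n\geq 2$, and $H$ a $v$-generic polarization. The moduli space $M:=M_H(v)$ of $H$-stable sheaves of class $v$, assumed non-empty, is smooth and projective of dimension $2n$. Fix a universal sheaf $\U$ over $X\times M$, twisted by a Brauer class $\theta$ of $M$, and denote by
\[
\Phi_\U:D^b(X)\longrightarrow D^b(M,\theta)
\]
the integral transform with kernel $\U$. Composing $\Phi_\U$ with its right adjoint gives a monad on $D^b(X)$ with kernel
\[
\A:=\pi_{13,*}\left(\pi_1^*\omega_X\otimes\pi_{12}^*\U^\vee\otimes\pi_{23}^*\U\right)[2]\ \in\ D^b(X\times X),
\]
the projections being those of $X\times M\times X$. Let $\eta:\ko_{\Delta_X}\to\A$ be its unit. Since $\A$ is a direct image from $X\times M\times X$, each class $y\in H^{2k}(M,\ko_M)$ acts on it by a morphism $y:\A\to\A[2k]$. The morphisms $y\circ\eta$ combine to give
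\[
\alpha:\ \bigoplus_{k=0}^{n-1}\ko_{\Delta_X}\otimes_\CC H^{2k}(M,\ko_M)[-2k]\ \longrightarrow\ \A.
\]

\begin{thm}\label{thm-main}
The morphism $\alpha$ is an isomorphism, for all $X$, $v$, and $H$ as above. Consequently:
\begin{enumerate}
\item\label{item-sum} A non-zero class $t\in H^2(M,\ko_M)$ determines an isomorphism $\A\cong\bigoplus_{k=0}^{n-1}\ko_{\Delta_X}[-2k]$.
\item\label{item-faithful} The unit $\eta$ embeds $\ko_{\Delta_X}$ as a direct summand of $\A$, and $\Phi_\U$ is faithful.
\end{enumerate}
\end{thm}

This contains the splitting theorem of Markman and Mehrotra \cite[Theorems 1.1 and 2.2]{MM}, on which the rest of their paper is built. They prove that $\alpha$ is invertible when $M=X^{[n]}$ and $\U$ is the universal ideal sheaf, and they prove part (\ref{item-faithful}) for all $v$. Their treatment of $X^{[n]}$ goes through Haiman's theorems, the Bridgeland--King--Reid equivalence, and Scala's computations of invariants; see \cite{KS} for further results by this method. For part (\ref{item-faithful}) they give a second argument. It uses the functoriality of Hochschild homology, its comparison with singular cohomology, and the Hodge isometry $v^\perp\cong H^2(M,{\mathbb Z})$.

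Addington \cite[Theorem 2]{Ad} treated $X^{[n]}$ independently. With the help of the nested Hilbert scheme he computes four auxiliary compositions of functors, then the maps between them, and finally the monad structure. He conjectured that the result holds for every $M$. The conjecture was verified for certain moduli spaces of torsion sheaves in \cite[Theorem A]{ADM}, and further cases are reached by deformation in \cite[Section 6]{MM}. To our knowledge the general case was open. It also appears as a hypothesis in \cite[Theorems 1.3 and 1.9]{MM}, and that hypothesis may now be dropped.

\subsection{A relation satisfied by the modular complex}
The earlier computations of $\A$ require information about the restrictions of $\U$ to the slices $\{x\}\times M$. We compose the two functors in the opposite order, so that only extension groups of stable sheaves on $X$ are needed.

Trivialize $\omega_X$ and $\omega_M$, write the convolution of kernels as juxtaposition, and set
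\[
r:=2n-2,\qquad \V:=\U^\vee[2],\qquad \F:=\U\V.
\]
Then $\A=\V\U$. The object $\F$ lives over $M\times M$ and is called the {\em modular complex} in \cite{MM}. Let $\Delta\subset M\times M$ be the diagonal. The right adjoint of $\U$ is $\V$ and its left adjoint is $\V[r]$, so there are a counit and a unit
\[
\F\stackrel{\epsilon}{\longrightarrow}\ko_\Delta\stackrel{\iota}{\longrightarrow}\F[r].
\]
Fix a non-zero $t\in H^2(M,\ko_M)$, and let $t_\V:\V\to\V[2]$ be multiplication by $t$.

\begin{prop}\label{prop-relation}
There exist morphisms $z_k:\U\to\U[r-2k]$, $0\leq k\leq n-1$, such that
\begin{equation}\label{eq-relation}
\iota\circ\epsilon\ =\ \sum_{k=0}^{n-1}z_k\,t_\V^k\ :\ \U\V\longrightarrow\U\V[r].
\end{equation}
\end{prop}

The adjunctions turn Equation (\ref{eq-relation}) into a right inverse of $\alpha$, and Theorem \ref{thm-main} follows (Section \ref{sec-splitting}). The proposition is proven in Sections \ref{sec-diagonal} and \ref{sec-atiyah}. Away from $\Delta$ the object $\F[-1]$ is a vector bundle of rank $r$, so its Atiyah class satisfies a Cayley--Hamilton equation of degree $r$ there. Over all of $M\times M$ that equation fails, and the error is a non-zero multiple of $\iota\circ\epsilon$. The K\"unneth decomposition of the coefficients then gives (\ref{eq-relation}).

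The model for this argument is the method of Ellingsrud--Str{\o}mme \cite{ES}, Beauville \cite{Be2}, and Markman \cite{Ma1}. They find generators for the cohomology of a moduli space by expressing the class of its diagonal in terms of universal classes. The local form of $\F$ and the Chern class computation used below are due to Markman \cite[Theorem 1 and Lemma 4]{Ma1}, \cite[Section 4]{Ma2}; short proofs of both are included. The new ingredient is the use of the characteristic polynomial itself, which is a morphism of kernels, in place of its traces.

\subsection{Notational conventions}\label{sec-conventions}
Functors are derived, and shifts are omitted from the names of morphisms. The symbol $\circ$ is reserved for composition of morphisms. Juxtaposition of kernels, or of morphisms of kernels, denotes convolution. We work in the analytic topology, as GAGA permits. The class $\theta$ is torsion, and we represent it by a cocycle of roots of unity.

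Besides Serre duality and the formalism of Atiyah classes, we use the following standard facts.
\begin{enumerate}
\item[(a)] For sheaves $E$, $E'$ in $M$, the dimensions of $\Ext^i(E,E')$, $i=0,1,2$, are $(1,2n,1)$ if $E\cong E'$, and $(0,r,0)$ otherwise. The germ of $(M,\U)$ at $E$ is the universal deformation of $E$ (\cite{Mu}, \cite[Section 4.5]{HL}).
\item[(b)] $M$ is an irreducible holomorphic symplectic manifold \cite{Be1,Hu,OG,Y1,Y2}. Thus, if $\sigma$ denotes the symplectic form, then $\sigma^n$ trivializes $\omega_M$, and
\[
H^0(M,\Omega^r_M)=\CC\sigma^{n-1},\qquad H^*(M,\ko_M)=\CC[t]/(t^{n+1}).
\]
\item[(c)] Kernels between smooth projective varieties, twisted or not, form a $2$-category. In it a kernel $\sP$ from $S$ to $T$ has right adjoint $\sP^\vee\otimes\omega_S[\dim S]$ and left adjoint $\sP^\vee\otimes\omega_T[\dim T]$ \cite[Section 3.2]{CW}.
\item[(d)] If $Z$ is a closed submanifold of codimension $c$ in a complex manifold, then the local cohomology sheaves $\sH^i_Z(\ko)$ vanish for $i<c$ \cite{Sch}.
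\end{enumerate}

\section{A splitting of the monad}\label{sec-splitting}

In this section we deduce Theorem \ref{thm-main} from Proposition \ref{prop-relation}. Let $\tau:\A[r]\to\ko_{\Delta_X}$ be the counit of the adjunction $\V[r]\dashv\U$. Two of the triangle identities read
\begin{equation}\label{eq-triangle}
(\epsilon\U)\circ(\U\eta)=\id_\U,\qquad(\tau\V)\circ(\V\iota)=\id_\V.
\end{equation}
The class $t$ acts on $\A$ by $t_\V\U$. By fact (b), the components of $\alpha$ are therefore
\[
\alpha_k:=(t_\V^k\U)\circ\eta\ :\ \ko_{\Delta_X}[-2k]\longrightarrow\A,\qquad 0\leq k\leq n-1.
\]

\begin{proof}[Proof of Theorem \ref{thm-main}]
\underline{Step 1:} We construct a right inverse of $\alpha$. Given $f:\U\V\to\U\V[r]$, let $f^\sharp:\A\to\A$ be the composition
\[
\V\U\xrightarrow{\ \V\U\eta\ }\V\U\V\U\xrightarrow{\ \V f\U\ }\V\U\V\U[r]\xrightarrow{\ \tau\V\U\ }\V\U.
\]
It depends linearly on $f$. The identities (\ref{eq-triangle}) give
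\[
(\iota\circ\epsilon)^\sharp=\left[(\tau\V\U)\circ(\V\iota\U)\right]\circ\left[(\V\epsilon\U)\circ(\V\U\eta)\right]=\id_\A.
\]
Set $\rho_k:=\tau\circ(\V z_k):\A\to\ko_{\Delta_X}[-2k]$. When $f=z_kt_\V^k$, the morphisms $z_k$ and $\tau$ involve only the first two factors of $\V\U\V\U$, while $\eta$ and $t_\V^k$ involve only the last two. Hence $f^\sharp$ is the convolution of $\rho_k$ with $\alpha_k$. This equals $\alpha_k\circ\rho_k$, by the interchange law and the fact that $\ko_{\Delta_X}$ is the unit for convolution. No signs arise, as all degrees are even. Equation (\ref{eq-relation}) thus yields
\[
\id_\A=\sum_{k=0}^{n-1}\alpha_k\circ\rho_k.
\]

\underline{Step 2:} We show that $\alpha$ induces isomorphisms on cohomology sheaves. It induces split surjections, by Step 1. So $\sH^j(\A)=0$ unless $j=2k$ with $0\leq k\leq n-1$. Moreover $\ko_{\Delta_X}$ is indecomposable, so for each such $k$ either $\sH^{2k}(\alpha)$ is an isomorphism or $\sH^{2k}(\A)=0$.

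Suppose that $\sH^{2k}(\A)=0$ for some $k$ in this range. We have $\alpha_{n-1}=t^{n-1-k}\circ\alpha_k$, so the surjection $\sH^{2n-2}(\alpha)$ factors through $\sH^{2k}(\A)$. Hence $\sH^{2n-2}(\A)=0$, and $\A$ lies in degrees $\leq 2n-4$. Extension groups of coherent sheaves on $X\times X$ vanish in degrees above $4$, and so $\Hom(\ko_{\Delta_X},\A[2n+2])=0$. On the other hand, adjunction and Serre duality on $X\times M$ give
\[
\Hom(\ko_{\Delta_X},\A[2n+2])\cong\Hom(\U,\U[2n+2])\cong\Hom(\U,\U)^*\neq0.
\]
This contradiction shows that $\alpha$ is an isomorphism.

Part (\ref{item-sum}) follows, and $\eta=\alpha_0$ has a left inverse. Adjunction identifies the action of $\Phi_\U$ on morphisms with composition with the unit. Hence $\Phi_\U$ is faithful.
\end{proof}

The following is the conjecture of \cite{Ad}, in the form given in \cite[Section 1.1]{ADM}.

\begin{cor}
$\Phi_\U$ is a $\PP^{n-1}$-functor with cotwist $[-2]$.
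\end{cor}

\begin{proof}
The monad has the required form by Theorem \ref{thm-main}, and the two adjoints differ by the shift $[2n-2]$. The remaining condition concerns the composition $(\V\epsilon\U)\circ(\alpha_1\A):\A[-2]\to\A$. It equals $t_\V\U$, because $(\V\epsilon)\circ(\eta\V)=\id_\V$. So it carries the summand $\alpha_k$ identically to the summand $\alpha_{k+1}$ for $k<n-1$, as required.
\end{proof}

\section{The modular complex along the diagonal}\label{sec-diagonal}

We show in this section that $\iota\circ\epsilon$ accounts for all morphisms $\F\to\F[r]$ which vanish away from $\Delta$. Using the projections of $M\times X\times M$, set
\[
\K:=\F[-1]=\pi_{13,*}R\SheafHom(\pi_{12}^*\U,\pi_{23}^*\U)[1].
\]

\begin{lem}\label{lem-local}
\begin{enumerate}
\item\label{item-bundle} Over the complement of $\Delta$, the object $\K$ is a twisted vector bundle of rank $r$.
\item\label{item-model} Near each point of $\Delta$, it is represented by a complex
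\[
\ko\stackrel{s}{\longrightarrow}\ko^{2n}\stackrel{s'}{\longrightarrow}\ko
\]
in degrees $-1,0,1$. The entries of $s$ generate the ideal $\sI_\Delta$, and so do the entries of $s'$.
\item\label{item-trivial} The sheaves $\sH^0(\F)$ and $\sH^{-2}(\F|_\Delta)$ are both isomorphic to $\ko_\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
The formation of $\K$ commutes with derived base change. A minimal free complex representing $\K$ near $(E,E')$ thus has rank $\dim\Ext^{i+1}(E,E')$ in degree $i$. Fact (a) now gives part (\ref{item-bundle}) and the ranks in part (\ref{item-model}).

Let $T\subset M\times M$ be an Artinian subscheme supported at $(E,E)$, and let $\U_1$, $\U_2$ be the two pullbacks of $\U$ to $X\times T$. Then $\Hom(\U_1,\U_2)=\ker(s|_T)\subset\ko_T$. So $s|_T=0$ if and only if $\id_E$ extends to a homomorphism $\U_1\to\U_2$. Such an extension is an isomorphism, by flatness. By universality it exists if and only if the two maps $T\to M$ agree, that is, if and only if $T\subset\Delta$. Hence the entries of $s$ generate $\sI_\Delta$. Relative Serre duality identifies $\K^\vee$ with the pullback of $\K$ by the transposition of $M\times M$, so the same holds for $s'$.

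By part (\ref{item-model}), the cohomology sheaves of $\F|_\Delta$ in degrees $-2$ and $0$ are line bundles with fibers $\Hom(E,E)$ and $\Ext^2(E,E)$, and the latter line bundle equals $\sH^0(\F)$. The identity trivializes the first and the trace trivializes the second.
\end{proof}

\begin{lem}\label{lem-factor}
Let $N$ be a vector bundle over $M\times M$ and $f:\F\to\F\otimes N[r]$ a morphism whose restriction to the complement of $\Delta$ vanishes. Then
\[
f=(\iota\otimes\id_N)\circ b\circ\epsilon
\]
for some section $b:\ko_\Delta\to N|_\Delta$.
\end{lem}

\begin{proof}
Let $\G:=R\underline{\Gamma}_\Delta(\F[r])$ be the local cohomology complex. Near a point of $\Delta$, the object $\F[r]$ is the complex of Lemma \ref{lem-local} (\ref{item-model}), starting in degree $-2n$. As $\Delta$ has codimension $2n$, fact (d) shows that $\G$ lies in degrees $\geq0$, and that locally
\[
\sH^0(\G)=\ker\left[s:\sH^{2n}_\Delta(\ko)\to\sH^{2n}_\Delta(\ko)^{2n}\right].
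\]
This sheaf is annihilated by $\sI_\Delta$. Consequently,
\[
\sH^0(\G)\cong\sH^0R\SheafHom(\ko_\Delta,\G)\cong\sH^0R\SheafHom(\ko_\Delta,\F[r])\cong\sH^{r-2n}(\F|_\Delta)\cong\ko_\Delta.
\]
The third isomorphism is duality for the embedding of $\Delta$, whose normal bundle has trivial determinant. The last is Lemma \ref{lem-local} (\ref{item-trivial}).

The morphism $f$ lifts to $\G\otimes N$, since it vanishes off $\Delta$. Now $\F$ lies in degrees $\leq0$ and $\G$ in degrees $\geq0$. Hence $f$ factors as
\[
\F\longrightarrow\sH^0(\F)\longrightarrow\sH^0(\G)\otimes N\longrightarrow\F\otimes N[r],
\]
where the outer arrows are the canonical ones. For the same reasons $\epsilon$ factors through $\sH^0(\F)\cong\ko_\Delta$, and $\iota$ factors through $\sH^0(\G)\cong\ko_\Delta$. Neither $\epsilon$ nor $\iota$ vanishes, by (\ref{eq-triangle}), and the endomorphisms of $\ko_\Delta$ are scalars. So the outer arrows are non-zero multiples of $\epsilon$ and $\iota\otimes\id_N$.
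\end{proof}

\section{The characteristic polynomial of the Atiyah class}\label{sec-atiyah}

\subsection{Atiyah classes}
We recall the definitions; see \cite{At} and \cite[Section 10.1]{HL}. The cocycle $\theta$ is locally constant, so $\theta^{-1}\boxtimes\theta$ is canonically trivial near $\Delta$. Thus
\[
0\to\sI_\Delta/\sI_\Delta^2\to\ko_{M\times M}/\sI_\Delta^2\to\ko_\Delta\to0
\]
is an exact sequence of kernels from $(M,\theta)$ to itself. Let $\sP$ be a kernel from a smooth projective variety $S$, possibly twisted, to $(M,\theta)$. Write $\Omega^i$ for the pullback of $\Omega^i_M$ to $S\times M$ from the second factor. Convolving the above extension class with $\sP$ defines the {\em Atiyah class} of $\sP$ relative to $S$,
\[
a_\sP:\sP\longrightarrow\sP\otimes\Omega^1[1].
\]
Associativity of convolution gives
\begin{equation}\label{eq-atiyah}
a_{\sP\sQ}=a_\sP\sQ
\end{equation}
for every kernel $\sQ$ with target $S$. In particular, $a_\sP$ restricts to the usual Atiyah class over each fiber of $S\times M\to S$.

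Composition and exterior product define powers $a_\sP^j:\sP\to\sP\otimes\Omega^j[j]$. Set $p_j:=\tr(a_\sP^j)$. The Chern classes $c_j=c_j(\sP)\in H^j(S\times M,\Omega^j)$ are defined by $c_0=1$ and Newton's identities
\begin{equation}\label{eq-newton}
\sum_{i=0}^{j-1}(-1)^ic_i\cdot p_{j-i}=(-1)^{j-1}j\,c_j,\qquad j\geq1.
\end{equation}
When $S$ is a point and there is no twist, these are the usual Chern classes in Hodge cohomology, with $c_j$ rescaled by the $j$-th power of a fixed non-zero constant. The same definition applies to twisted complexes on any projective manifold with a locally constant cocycle. The total Chern class commutes with pullback and is multiplicative in exact triangles. The twist does not affect these properties, since constants commute with differentiation.

Suppose that $\sP$ is a twisted vector bundle of rank $e$ over some open set. There $a_\sP$ is the obstruction to a holomorphic connection in the direction of $M$. It is represented by $\bar\partial\nabla$, for a $C^\infty$ such connection $\nabla$. In a local frame $\bar\partial\nabla$ is an $e\times e$ matrix of $(1,1)$-forms, and forms of even degree commute. By (\ref{eq-newton}), the classes $(-1)^ic_i$ are represented by the coefficients of the characteristic polynomial of this matrix. The Cayley--Hamilton theorem therefore gives, over that open set,
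\begin{equation}\label{eq-CH}
\sum_{i=0}^e(-1)^ic_i\cdot a_\sP^{e-i}=0,\qquad\mbox{and}\qquad c_i=0\ \mbox{ for }i>e.
\end{equation}

\subsection{Proof of the relation}
Set $c_i:=c_i(\K)\in H^i(M\times M,\Omega^i)$ and
\[
\chi:=\sum_{i=0}^r(-1)^ic_i\cdot a_\K^{r-i}\ :\ \K\longrightarrow\K\otimes\Omega^r[r].
\]

\begin{lem}\label{lem-chi}
The morphism $\chi$ is non-zero, and its restriction to the complement of $\Delta$ vanishes.
\end{lem}

\begin{proof}
The second statement follows from Lemma \ref{lem-local} (\ref{item-bundle}) and Equation (\ref{eq-CH}).

Suppose that $\chi=0$. By (\ref{eq-newton}), the vanishing of $\tr(a_\K\cdot\chi)$ gives $c_{r+1}=0$, and then the vanishing of $\tr(a_\K^2\cdot\chi)$ gives $c_{r+2}=0$. Fix a point $m\in M$ and let $\K_m$ be the restriction of $\K$ to $\{m\}\times M$. As $r+2=2n$, it suffices to show that $c_{2n}(\K_m)\neq0$.

Let $\beta:\widehat M\to M$ be the blow-up of $m$, let $D$ be the exceptional divisor, and set $d:=c_1(\ko(D))$. Near $D$ the twist is trivial and $\beta^*\K_m$ is the pullback of the complex in Lemma \ref{lem-local} (\ref{item-model}). The entries of $\beta^*s$ generate the ideal of $D$, and so do those of $\beta^*s'$. Hence $\beta^*s'$ has image $\ko(-D)$, and $\beta^*s$ extends to an embedding of $\ko(D)$ as a subbundle of $\ker(\beta^*s')$. It follows that $\beta^*\K_m$ has only two non-zero cohomology sheaves, $\sH^1\cong\ko_D$ and $\sH^0$. The torsion subsheaf of $\sH^0$ is $\ko(D)/\ko$, and the quotient by it is a twisted vector bundle $W$ of rank $r$ over $\widehat M$. We get
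\[
\beta^*c(\K_m)=c(W)\cdot c(\ko(D)/\ko)\cdot c(\ko_D)^{-1}=c(W)(1+d)(1-d).
\]
We have $d\cdot\beta^*c_i(\K_m)=0$ for $i>0$, because $\beta$ maps $D$ to a point. Dividing by $1-d^2$ thus yields
\[
c(W)=\beta^*c(\K_m)+d^2+d^4+\cdots+d^{2n}.
\]
The class $c_{2n}(W)$ vanishes, since $W$ has rank $r<2n$. Therefore $\beta^*c_{2n}(\K_m)=-d^{2n}$. This is non-zero, as the top self-intersection of $D$ is $-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-relation}]
Regard $\chi$ as a morphism $\F\to\F\otimes\Omega^r[r]$. By Lemmas \ref{lem-factor} and \ref{lem-chi}, it equals $(\iota\otimes\id)\circ b\circ\epsilon$ for a non-zero $b\in H^0(M,\Omega_M^r)$. By fact (b) we have $b=\lambda\sigma^{n-1}$ with $\lambda\in\CC^*$. Take the exterior product with $\sigma$, and trivialize $\Omega^{2n}$ by $\sigma^n$, to obtain
\[
\sigma\wedge\chi=\lambda\,\iota\circ\epsilon.
\]

It remains to expand the left hand side. For $i\leq r$, the K\"unneth formula and fact (b) give
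\[
c_i=\sum_{0\leq2k\leq i}t^k\boxtimes c_{i,k},\qquad c_{i,k}\in H^{i-2k}(M,\Omega^i_M).
\]
Only indices $k\leq n-1$ occur. In the convolution $\F=\U\V$, the first factor of $M\times M$ is the source of $\V$ and the second is the target of $\U$. So $t^k$ acts on $\F$ through $\V$, and $c_{i,k}$ acts through $\U$. The Atiyah class also acts through $\U$, by (\ref{eq-atiyah}). Equation (\ref{eq-relation}) therefore holds with
\[
z_k:=\lambda^{-1}\,\sigma\wedge\sum_{i=2k}^r(-1)^ic_{i,k}\cdot a_\U^{r-i}\ :\ \U\longrightarrow\U\otimes\Omega^{2n}[r-2k]\cong\U[r-2k].\qedhere
\]
\end{proof}

\end{document}
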